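\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cut}{\backslash\backslash}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NP}{\textbf{NP}}
\newcommand{\coNP}{\textbf{co-NP}}

\begin{document}

\title[The complexity of fibredness]{The computational complexity of fibredness for knots and for 3-manifolds with small Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that deciding whether a knot in a fixed closed orientable 3-manifold is fibred lies in $\NP\cap\coNP$. Membership of \coNP\ is new even for the 3-sphere. The same holds for deciding whether a triangulated irreducible orientable 3-manifold with first Betti number one fibres over the circle. For first Betti number two it fails, unless the non-deterministic exponential time hypothesis is false.
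\end{abstract}

\maketitle

\section{Introduction}

A 3-manifold is \emph{fibred} if it is a surface bundle over the circle. A knot is \emph{fibred} if its exterior is such a bundle, with a Seifert surface as fibre. Stallings \cite{St} characterised fibrations in terms of the fundamental group, and Thurston \cite{Th} showed that they are organised by the faces of his norm ball. Fibredness can be decided using normal surfaces \cite{JT,TW}. It is also detected by knot Floer homology \cite{Gh,Ni} and by twisted Alexander polynomials \cite{FV}.

When a manifold does fibre, there is a short proof of this. Schleimer \cite{Sc} placed the problem in \NP\ for closed orientable irreducible atoroidal manifolds, and Baroni \cite{Ba} recently did so for all compact orientable 3-manifolds. This paper is about the opposite question: is there a short proof that a knot or a manifold does \emph{not} fibre? To our knowledge this has been open even for classical knots. The invariants above are not known to help, as no polynomial-time verification of knot Floer homology is available, nor a polynomial bound on the finite quotients needed in \cite{FV}.

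There are two difficulties. For a single cohomology class, one needs evidence that the complement of a surface is not a product. When the first Betti number $b_1$ exceeds one, infinitely many classes must be excluded at once. Lackenby and Yazdi \cite{LY} overcame the second difficulty for a different problem, that of knot genus in a fixed 3-manifold. We apply their idea to fibredness, and we deal with the first difficulty using double covers.

Following \cite{LY}, we fix a closed orientable 3-manifold $M$ and a diagram $D$ of a framed link $L$ on which surgery gives $M$.

\medskip
\noindent\textbf{Problem}: \textsc{Fibred knot in the fixed 3-manifold $M$}.\\
\emph{Input}: A knot $K$, given by a diagram of $K\cup L$ extending $D$.\\
\emph{Input size}: The number $c$ of crossings that involve $K$.\\
\emph{Question}: Is $K$ a fibred knot in $M$?

\begin{thm}\label{knot}
For every closed orientable 3-manifold $M$, the problem \textsc{Fibred knot in the fixed 3-manifold $M$} lies in $\NP\cap\coNP$.
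\end{thm}

From now on, 3-manifolds are compact, connected and orientable. A class in $H^1(X;\Q)$ is \emph{fibred} if some positive multiple of it is induced by a fibration $X\to S^1$. For a single class, the manifold need not be fixed.

\medskip
\noindent\textbf{Problem}: \textsc{Fibred class}.\\
\emph{Input}: A triangulated 3-manifold $X$ and an integral simplicial 1-cocycle $\phi$.\\
\emph{Input size}: The number of tetrahedra plus the number of binary digits of $\phi$.\\
\emph{Question}: Is the class of $\phi$ fibred?

\begin{thm}\label{class}
\textsc{Fibred class} lies in $\NP\cap\coNP$. In particular, so does the problem of deciding whether a triangulated 3-manifold with $b_1\le1$ is fibred.
\end{thm}

This covers oriented links in $S^3$ with any number of components. For larger Betti number we have the following.

\begin{thm}\label{unary}
Fix $B$. Deciding whether a triangulated 3-manifold $X$ with $b_1(X)\le B$ is fibred lies in $\NP\cap\coNP$, provided that the input includes integral cocycles, written in unary, that form a basis for $H^1(X;\Q)$.
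\end{thm}

\begin{remark}\label{sphere}
The connected sum of a fibred manifold with a closed manifold $Z$ is fibred exactly when $Z=S^3$. So for reducible inputs, Theorems \ref{class} and \ref{unary} require that 3-sphere recognition lies in \coNP. Zentner \cite{Ze} proved this assuming the generalised Riemann hypothesis, and a recent preprint of Baldwin and Sivek \cite{BS} removes the assumption. We use it only for non-prime inputs that have a closed summand. Theorem \ref{knot}, the irreducible cases of Theorems \ref{class} and \ref{unary}, and all our other results are independent of it.
\end{remark}

One might expect the unary basis in Theorem \ref{unary} to be an artefact of the method. The next result shows that it is not.

\begin{thm}\label{hard}
Given a 3-CNF formula with $n$ variables and no repeated clauses, one can construct in time $2^{O(\sqrt n)}$ a triangulated 3-manifold with toroidal boundary and $b_1=2$ that is fibred if and only if the formula is satisfiable.
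\end{thm}

Let $t$ denote the number of tetrahedra. Under the exponential time hypothesis, it follows that no algorithm decides fibredness for $b_1=2$ in time $t^{o(\log t)}$. Under the non-deterministic version of that hypothesis, the problem is not in \coNP, and so the bound $b_1\le 1$ in Theorem \ref{class} is sharp.

The construction also has an unconditional consequence. It answers the question in \cite[Section 1.2]{LY} of whether the norm ball can have superpolynomially many vertices when $b_1$ is bounded.

\begin{thm}\label{faces}
There are a constant $\kappa>0$ and triangulated 3-manifolds with $b_1=2$ and $t\to\infty$ whose Thurston norm balls have at least $t^{\kappa\log t}$ fibred faces.
\end{thm}

\subsection{Ingredients of the proofs}

(1) The key observation of \cite[Theorem 4.1]{LY} is that the vertices of the dual Thurston ball are integral, and so a bound on the norms of a basis confines them to a small box. We use it in the following form, in which the ball never has to be computed. Write $x$ for the Thurston norm. Call $u,v\in\Q^b$ \emph{$m$-equivalent} if $a\cdot u$ and $a\cdot v$ have the same sign ($+$, $-$ or $0$) for every $a\in\Z^b$ with $\|a\|_\infty\le2m$.

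\begin{thm}\label{walls}
Let $\phi_1,\dots,\phi_b$ be integral classes forming a basis for $H^1(X;\Q)$, with $x(\phi_i)\le m$ for some integer $m\geq 1$. Whether $\sum u_i\phi_i$ is fibred depends only on the $m$-equivalence class of $u$. For fixed $b$, the equivalence classes can be listed, as systems of linear equations and inequalities, in time polynomial in $m$.
\end{thm}

(2) Recognising products using the Thurston norm. An \emph{incompressible cobordism} is an irreducible 3-manifold $N$ with exactly two boundary components $R_-$ and $R_+$, both incompressible and of positive genus. Given a basis $\{e_i\}$ for $H^1(N;\Z/2)$, the \emph{test covers} are $N$ itself and the double covers given by the classes $e_i$ and $e_i+e_j$, $i\ne j$.

\begin{thm}\label{product}
An incompressible cobordism $N$ is a product if and only if every test cover $\tilde N$ satisfies the following, where $\tilde R_+$ is the preimage of $R_+$:
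\begin{enumerate}
\item[(a)] $H_1(\tilde R_+;\Z)\to H_1(\tilde N;\Z)$ is an isomorphism;
\item[(b)] the Thurston norm of $\tilde N$ vanishes identically.
\end{enumerate}
\end{thm}

Characteristic product regions were used to detect fibredness by Ni \cite{Ni}, and making the non-product part homologically visible in a cover is an idea from Agol's virtual fibring criterion \cite{Ag}. The point here is that quadratically many double covers suffice. The recognition of $T^2\times I$ was studied in \cite{HH}.

\medskip
(3) Cutting along a surface whose genus may be exponentially large. As in \cite{La,Ba}, most of the genus lies in an $I$-bundle and can be discarded. We write $Z\cut S$ for $Z$ cut along $S$.

\begin{thm}\label{cutting}
There is a polynomial-time algorithm whose input is a triangulated closed irreducible 3-manifold $Z$ and the vector, in binary, of a connected two-sided non-separating incompressible normal surface $S$. It either reports correctly that $Z\cut S$ is not a product, or triangulates an incompressible cobordism that is a product if and only if $Z\cut S$ is.
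\end{thm}

(4) Realising shortest path problems by 3-manifolds. A \emph{network} is a finite acyclic directed multigraph with distinct source and sink vertices and with a vector $w(e)\in\Z^2$ on each edge. A \emph{route} is a directed path from source to sink, and we assume that one exists. For $y\in\Q^2$, the weight of a route $\gamma$ is $y\cdot w(\gamma)$, where $w(\gamma)=\sum_{e\in\gamma}w(e)$. We call $y$ \emph{simple} if there is exactly one lightest route and exactly one heaviest route.

\begin{thm}\label{realise}
Given a network with weights in binary, one can construct in polynomial time a rational $\delta>0$ and a triangulated 3-manifold $Y$ bounded by three tori $T_0,T_1,T_2$, with bases $\mu_i,\ell_i$ for $H_1(T_i;\Z)$, such that the following hold.
\begin{enumerate}
\item For $\phi\in H^1(Y;\Q)$, the number $k=\phi(\mu_i)$ does not depend on $i$. Together with $y_1=\phi(\ell_1)$ and $y_2=\phi(\ell_2)$, it gives an isomorphism $H^1(Y;\Q)\cong\Q^3$.
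\item If $0<\|y\|_\infty<\delta$, the class $(1,y)$ is fibred if and only if $y$ is simple.
\end{enumerate}
\end{thm}

(5) Networks with many lightest routes. Part (1) below is essentially Carstensen's theorem \cite{Ca}. We need control over which routes occur, so we give a proof, adapted from the recursion of Mulmuley and Shah \cite{MS}; see also \cite{GR}.

\begin{thm}\label{paths}
Fix an interval $I_0\subset(0,1)$ with distinct rational endpoints.
\begin{enumerate}
\item Given $m$, one can construct in time $2^{O(m)}$ a network for which $2^{m^2}$ rational numbers $\lambda\in I_0$ give simple vectors $(\lambda,1)$ with distinct lightest routes.
\item Given a formula as in Theorem \ref{hard}, one can construct in time $2^{O(\sqrt n)}$ a network with the following property. If the formula is satisfiable, then $(\lambda,1)$ is simple for some rational $\lambda\in I_0$. Otherwise, it is simple for no $\lambda\in[0,1]$.
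\end{enumerate}
\end{thm}

\section{Preliminaries}

\subsection{Complexity theory}
To place a problem in $\NP\cap\coNP$, we give a polynomial-time verifier that accepts some certificate of polynomial size for every input, and that outputs the correct answer whenever it accepts. Linear algebra over $\Z$ and $\Q$, and linear programming, take polynomial time. By Lenstra's theorem \cite{Le}, so does finding an integer solution of a system of linear inequalities in a fixed number of variables, or showing that there is none.

The \emph{exponential time hypothesis} \cite{IP} implies that satisfiability of 3-CNF formulas with $n$ variables cannot be decided in time $2^{o(n)}$. Its \emph{non-deterministic} version \cite{CG} implies that unsatisfiability has no certificates verifiable in time $2^{o(n)}$.

\subsection{Thurston norm}
For $\phi\in H^1(X;\Z)$, the norm $x(\phi)$ is the least value of $\chi_-(S)=\sum_i\max\{0,-\chi(S_i)\}$ over properly embedded oriented surfaces $S$ dual to $\phi$, where the $S_i$ are the components of $S$. A cocycle $\phi$ determines a dual normal surface meeting each edge $e$ in $|\phi(e)|$ points. Hence
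\begin{equation}\label{normbound}
x(\phi)=O\big(t\max_e|\phi(e)|\big).
\end{equation}

\begin{thm}[Thurston \cite{Th}]\label{thurston}
We have $x=\max_{e\in E}e$, where the set $E$ of vertices of the dual ball is a finite subset of $\mathrm{Hom}(H^1(X;\Z),\Z)$. Let $C_e$ be the set of non-zero rational classes at which $e$ is the only maximiser. The set of fibred classes is a union of some of the sets $C_e$.
\end{thm}

This includes the case of a fibre with $\chi\ge0$, where $x$ vanishes and every non-zero class is fibred.

\begin{thm}[Lackenby {\cite[Theorems 1.5 and 1.6]{La}}]\label{lackenby}
The following problems lie in \NP.
\begin{enumerate}
\item Given a triangulated 3-manifold with arbitrary boundary, and a cocycle $\phi$ and an integer $n$ in binary, is $x(\phi)=n$?
\item Given a triangulated closed 3-manifold with $b_1>0$, is it irreducible?
\end{enumerate}
\end{thm}

\subsection{Criteria for fibring}
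Let $X$ have non-empty toroidal boundary, and let $\phi$ be a non-zero rational class. The \emph{Novikov ring} $\Lambda_\phi$ consists of the formal integer combinations of elements $g\in\pi_1X$ that have, for each $C$, only finitely many terms with $\phi(g)\le C$. The same construction for $\pi_1X/\ker\phi$ gives a ring $\bar\Lambda_\phi\cong\Z((z))$, whose units are the series with lowest coefficient $\pm1$. We use three standard facts.
\begin{enumerate}
\item[(F1)] If $H_1(X;\Lambda_\phi)=0$, then $\phi$ is fibred. Indeed, by Sikorav's theorem \cite{Si} (see also \cite{Ki}), one of $\pm\phi$ lies in the Bieri--Neumann--Strebel invariant. By \cite[Theorem E]{BNS} and the Poincar\'e conjecture, the rational classes in this invariant are fibred.
\item[(F2)] If $\phi$ is fibred, then $H_1(X;\bar\Lambda_\phi)=0$, and the Alexander polynomial of $\phi$ has lowest coefficient $\pm1$.
\item[(F3)] If $X$ is cut along incompressible tori, then $\phi$ is fibred if and only if its restriction to every piece is fibred. Such tori can be made transverse to a fibration \cite{Th}, and homotopic fibrations of a torus are isotopic; compare \cite[Theorem 4.2]{EN}.
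\end{enumerate}

\subsection{Normal surfaces}
Normal surfaces are given by their vectors, in binary. The orbit-counting algorithm of Agol, Hass and Thurston \cite{AHT} finds the vectors and Euler characteristics of the components in polynomial time. Its weighted form also tests whether a connected surface is two-sided and finds the dual cocycle. For this, apply it to the pairs consisting of a point of the surface on an edge and a direction along that edge, weighted by the directed edge.

An oriented normal surface is \emph{taut} if it is incompressible, it minimises $\chi_-$ in its class, and no non-empty union of its components is null-homologous. The following is a consequence of \cite[Theorem 3.3 and Corollary 3.4]{TW}; see \cite[Section 6]{LY}.

\begin{thm}[Tollefson--Wang]\label{tw}
Let $\phi$ be a non-zero integral class on a closed irreducible triangulated 3-manifold. There are compatible oriented fundamental surfaces $G_i$ such that $\phi$ is dual to a non-negative combination of the $[G_i]$, and every non-empty normal sum $\sum n_iG_i$ can be oriented to be taut with class $\sum n_i[G_i]$.
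\end{thm}

The coordinates of a fundamental surface are at most $t2^{7t+2}$ \cite[Lemma 6.1]{HLP}. We also need two facts about spheres, both recalled in \cite[Section 8]{LY}. By a theorem of King, a reducible manifold contains an essential normal sphere of weight at most $2^{185t^2}$. By \cite[Theorem 11.4]{La}, the result of cutting along a normal sphere can be triangulated in polynomial time.

\section{Main Theorems}

Here we deduce Theorems \ref{knot}--\ref{unary}, \ref{hard} and \ref{faces} from the five ingredients, which are established in Sections \ref{sec:walls}--\ref{sec:paths}.

\begin{proof}[Proof of Theorem \ref{class}]
\textbf{Step 1: Degenerate cases.} If $\phi$ is null-cohomologous, or some boundary component is not a torus, the answer is no. Assume otherwise. If $X$ is $S^2\times S^1$ or a solid torus, the answer is yes, and recognising these manifolds is in \NP\ \cite[Theorem 3]{Iv}.

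If $X$ is not prime, the answer is no. The certificate is then an essential normal sphere of weight at most $2^{185t^2}$. The verifier cuts along it and caps off with balls, obtaining one or two manifolds. For each of these that is closed, the certificate includes a proof that it is not $S^3$, as in Remark \ref{sphere}.

\medskip
\textbf{Step 2: Doubling.} In all remaining cases, $X$ is irreducible and its boundary is empty or incompressible. Let $Z$ be $X$ if $X$ is closed, and the double of $X$ otherwise. Then $Z$ is irreducible. We certify this by Theorem \ref{lackenby}, and it implies that $X$ is irreducible.

Pull $\phi$ back by the folding map $Z\to X$. If $\phi$ is fibred, so is its pull-back. Conversely, folding sends the kernel of the pull-back onto the kernel of $\phi$. So if the pull-back is fibred, then $\ker\phi$ is finitely generated and $\phi$ is fibred by \cite{St}. We may therefore work in $Z$, where we identify surfaces' homology classes with their duals.

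\medskip
\textbf{Step 3: A candidate fibre.} The certificate gives disjoint connected oriented normal surfaces $S_1,\dots,S_r$ whose classes are linearly independent and span a subspace containing $\phi$. It also gives a proof that $S=S_1$ satisfies $\chi_-(S)=x([S])$. All this is verified using \cite{AHT} and Theorem \ref{lackenby}. For disjointness, one checks that the $S_i$ are the components of their normal sum.

Such surfaces exist with vectors of polynomial size. By Carath\'eodory's theorem, $\phi$ is a non-negative combination of linearly independent classes $[G_i]$ from Theorem \ref{tw}. The coefficients have polynomially many digits, by Cramer's rule. Clearing denominators gives a taut surface dual to a multiple of $\phi$, with a vector of polynomial size. Its components are norm-minimising, and we take a maximal independent set of them.

We claim that $\phi$ is fibred if and only if $[S]$ is proportional to $\phi$ and $Z\cut S$ is a product. One direction is clear. For the other, note that $S$ is not a sphere and is incompressible, because a compression would either reduce $\chi_-$ or produce a non-separating sphere. Each $[S_i]$ vanishes on loops in $S$, and hence so does $\phi$. Suppose that $\phi$ is fibred, with connected fibre $F$. Then $S$ lifts to a closed incompressible surface in the infinite cyclic cover $F\times\R$, which is isotopic to $F\times\{0\}$. Thus $S$ is homotopic to a fibre in $Z$, and therefore isotopic to one \cite{Wa}. This proves the claim.

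\medskip
\textbf{Step 4: Testing for a product.} If $[S]$ is not proportional to $\phi$, the answer is no. Otherwise the verifier applies Theorem \ref{cutting}. This gives either the answer no or an incompressible cobordism $N$. In the second case, it builds the polynomially many test covers and checks condition (a) of Theorem \ref{product}. It also computes a cohomology basis for each cover. The certificate supplies the norms of these basis elements, with proofs from Theorem \ref{lackenby}. A semi-norm vanishes exactly when it vanishes on a basis, so this decides (b), and hence whether $\phi$ is fibred.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unary}]
By \eqref{normbound}, the norms of the given basis are bounded by a number $m$ that is polynomial in the input size. List the $m$-equivalence classes, and find a rational point in each by linear programming. By Theorem \ref{walls}, $X$ is fibred if and only if one of the resulting classes is. Apply Theorem \ref{class} to each.
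\end{proof}

\begin{proof}[Proof of Theorem \ref{knot}]
\textbf{Step 1: A small basis.} Linking numbers determine whether $K$ is null-homologous. If it is not, the answer is no. Otherwise, let $X$ be its exterior and $\mu$ its meridian. By \cite[Theorem 1.8]{LY}, we can construct in polynomial time a triangulation of $X$ with $O(c)$ tetrahedra, and cocycles $\phi_1,\dots,\phi_b$ of total unary size $O(c^4)$ that form a basis for $H^1(X;\Z)$. In this construction $\mu$ is simplicial. The number $b=b_1(M)+1$ is fixed, and \eqref{normbound} gives a bound $x(\phi_i)\le m$ with $m$ polynomial in $c$.

\medskip
\textbf{Step 2: A short list of classes.} The knot is fibred if and only if some fibred class $\phi\in H^1(X;\Z)$ has $\phi(\mu)=1$. For each $m$-equivalence class, use Lenstra's algorithm to look for a point $u\in\Z^b$ in it with $\sum u_i\phi_i(\mu)=1$. Here a strict inequality $a\cdot u>0$ is written as $a\cdot u\ge1$. Keep one solution whenever there is one. By Theorem \ref{walls}, $K$ is fibred if and only if a class on this list is fibred.

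\medskip
\textbf{Step 3: Certification.} Apply Theorem \ref{class} to each class on the list. The result quoted in Remark \ref{sphere} can be avoided here. A closed summand of $X$ is a summand of $M$, so it belongs to a finite set depending only on $M$. By geometrisation and \cite{He}, each such summand other than $S^3$ has non-trivial residually finite fundamental group. A non-trivial homomorphism to a symmetric group of bounded degree therefore certifies that it is not $S^3$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{hard} and \ref{faces}]
Theorem \ref{realise} controls only the classes close to $(1,0,0)$. We attach pieces to $Y$ that lower $b_1$ to two and prevent all other classes from fibring.

\medskip
\textbf{Step 1: A fixed piece.} Let $P$ be the exterior of the two-bridge link with fraction $12/5$. This link has linking number $\pm2$ and Alexander polynomial $2-z_1-z_2+2z_1z_2$, for a suitable orientation. By (F2), no class that is positive on both meridians is fibred. On the other hand, $12/5=2+1/(2+1/2)$, so the link bounds a plumbing of three Hopf bands, and $P$ has a fibred class.

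Since the linking number is non-zero, restriction to a boundary torus $T$ is an isomorphism $H^1(P;\Q)\to H^1(T;\Q)$. Every open cone in the plane contains a basis for the integer lattice. Choose such a basis $\xi_1,\xi_2$ for $H^1(T;\Z)$ inside the above cone of non-fibred classes, and write classes as $u\xi_1-v\xi_2$. Then every fibred class has $uv>0$, and all classes with $v/u$ in some non-empty open interval are fibred.

Let $p=f_{j-1}$, $p'=q=f_j$ and $q'=f_{j+1}$ be Fibonacci numbers with $j\geq 3$ odd, so that $p'q-pq'=1$. The ratio $q/q'$ converges as $j\to\infty$. Hence there is an interval $I_0\subset(0,1)$ with rational endpoints such that, for all large $j$ and all rational $\lambda\in I_0$, the class
\begin{equation}\label{uv}
u=(1-\lambda)/q,\qquad v=\lambda/q'
\end{equation}
on $P$ is fibred.

\medskip
\textbf{Step 2: The manifold.} Apply Theorem \ref{paths} with this interval, and then Theorem \ref{realise}, to obtain $Y$ and $\delta$. Choose $j$ large, and polynomial in the size of the network, with $1/qq'<\delta$.

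For $i=1,2$, attach a copy of (pair of pants)$\,\times\,S^1$ to $T_i$, matching the circle factor with $\mu_i$ and a boundary curve of the pants with $\ell_i$. Orient the other two boundary curves so that the values $y_i',y_i''$ of a class on them satisfy $y_i=y_i'-y_i''$. Dehn fill three of the four new boundary tori so as to impose
\[ y_1''=y_2''=kp/q,\qquad y_2'=kp'/q'. \]
This creates Seifert fibred pieces $Q_1$ and $Q_2$. Glue $P$ along $T$ to the fourth torus, so that
\[ k=qu+q'v,\qquad y_1'=pu+p'v. \]
Call the result $X$. The Fibonacci gluings and fillings need only $O(j)$ layered tetrahedra. So $X$ is triangulated in time polynomial in the size of the network.

The pieces are arranged in a tree. Hence $X$ is orientable, and a rational class on $X$ is a compatible choice of classes on the pieces. Such a choice is freely determined by $(u,v)$, so $b_1(X)=2$. The gluing tori are incompressible. For $Y$ and $P$ this follows from homology, and for the $Q_i$ from $q,q'\ge2$.

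\medskip
\textbf{Step 3: Its fibred classes.} We use (F3). A class with $k=0$ vanishes on $Q_2$ and is not fibred. A class with $k\ne0$ is fibred on $Q_1$ and $Q_2$, as one sees by averaging a closed 1-form over the circle action. Scale so that $k=1$. These classes form an affine line, parametrised by $\lambda$ through \eqref{uv}, and the equations above give
\[ (y_1,y_2)=\frac1{qq'}(\lambda,1). \]
The restriction to $P$ can be fibred only when $0<\lambda<1$, and it is fibred when $\lambda\in I_0$. For $0<\lambda<1$, the restriction to $Y$ is fibred exactly when $(\lambda,1)$ is simple. With the network of Theorem \ref{paths}(2), this proves Theorem \ref{hard}.

With the network of Theorem \ref{paths}(1), we get $t\le2^{O(m)}$ and $2^{m^2}$ fibred classes on the line. Between any two of them is a rational $\lambda$ with two lightest routes, and so a non-fibred class. Cones over faces are convex. Hence these classes belong to distinct fibred faces, proving Theorem \ref{faces}.
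\end{proof}

\section{The walls between fibred cones}\label{sec:walls}

\begin{proof}[Proof of Theorem \ref{walls}]
Let $E$ be as in Theorem \ref{thurston}. For $e\in E$, the number $e(\phi_i)$ is an integer of modulus at most $x(\phi_i)\le m$. So the difference of two elements of $E$ has the form $u\mapsto a\cdot u$, with $a\in\Z^b$ and $\|a\|_\infty\le2m$. It follows that $m$-equivalent vectors have the same maximisers in $E$. Also, $0$ is equivalent only to itself. Theorem \ref{thurston} now gives the first assertion.

The equivalence classes are the rational points of the cells of an arrangement of at most $h=(4m+1)^b$ hyperplanes in $\R^b$. Such an arrangement has $O(h^b)$ cells. To list them, insert the hyperplanes one at a time, discarding empty sign patterns by linear programming.
\end{proof}

\section{Detecting products in double covers}

We use the characteristic submanifold $V$ of an irreducible 3-manifold $N$ with non-empty incompressible boundary \cite{JS,Jo}. Each component of $V$ is either an $I$-bundle meeting $\partial N$ in its horizontal boundary, or a Seifert fibred space meeting $\partial N$ in annuli and tori. The frontier of $V$ consists of essential annuli and tori. Every $\pi_1$-injective proper map of an annulus that is not properly homotopic into $\partial N$ is properly homotopic into $V$.

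\begin{proof}[Proof of Theorem \ref{product}]
A cover of a product is a product, and every class in it is dual to vertical annuli. So the conditions are necessary. Assume now that they hold. By (a) for $N$, restriction identifies $H^1(N;\Z/2)$ with $H^1(R_+;\Z/2)$. In particular, each $\tilde R_+$ is connected.

Let $\tilde N$ be a test cover and let $\gamma\in H_1(\tilde R_+;\Z)$. By (a), the dual of $\gamma$ extends over $\tilde N$. By (b), there is then an embedded union of spheres, tori, discs and annuli whose boundary on $\tilde R_+$ represents $\gamma$. Discs contribute nothing, by incompressibility. An annulus with both ends on $\tilde R_+$ contributes nothing, by (a). Therefore:
\begin{enumerate}
\item[($*$)] $\gamma$ is a sum of disjoint essential curves, each joined by an annulus to the preimage of $R_-$.
\end{enumerate}

If $R_+$ is a torus, ($*$) shows that every loop in $R_+$ is freely homotopic into $R_-$. Then $N$ is a product by \cite[Lemma 5.1]{Wa}.

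Suppose that $R_+$ has genus at least two. Put $\Phi=V\cap R_+$, and let $\tilde\Phi$ be its preimage in a test cover. The annuli in ($*$) project to $\pi_1$-injective annuli joining different components of $\partial N$. These are properly homotopic into $V$. Lifting the homotopies shows that $H_1(\tilde\Phi)\to H_1(\tilde R_+)$ is onto. In particular, $\Phi$ is non-empty. Moreover, a boundary curve of $\tilde\Phi$ has zero intersection number with every class, and so it separates $\tilde R_+$.

Suppose that $\Phi$ has a boundary curve $c$. It is essential and separating. Its two sides give a splitting $H^1(R_+;\Z/2)=U\oplus U'$ with both summands non-zero. Either some $e_i$ lies in neither summand, or there are $e_i\in U$ and $e_j\in U'$, and then $e_i+e_j$ lies in neither. In the corresponding test cover, each side of $c$ has connected preimage, whereas $c$ has two lifts. These lifts are non-separating boundary curves of $\tilde\Phi$, a contradiction.

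So $\Phi=R_+$. The component of $V$ containing $R_+$ is then an $I$-bundle over a closed surface, and hence is all of $N$. As $\partial N$ is disconnected, it is a product.
\end{proof}

\section{Cutting along a surface of large genus}

\begin{proof}[Proof of Theorem \ref{cutting}]
Let $N=Z\cut S$, which is an incompressible cobordism. The regions between parallel pieces of $S$ form an $I$-bundle $\mathcal B\subset N$, the \emph{parallelity bundle}, whose horizontal boundary lies in $\partial N$. By \cite[Theorem 9.3]{La}, one can compute the following in polynomial time: a handle structure for $N\cut\mathcal B$; the location in it of each vertical boundary annulus of $\mathcal B$; and, for each component of $\mathcal B$, its vertical annuli, the genus of its base, and whether it is twisted.

\medskip
\textbf{Step 1: Twisted components.} A twisted component contains a properly embedded M\"obius band. If $N$ were a product, the boundary of this band would be trivial in $H_1(\partial N;\Z/2)$, and so would bound a subsurface of $\partial N$. We would get a closed non-orientable surface in $N$. This is impossible, since the product embeds in $\R^3$. So if there is a twisted component, we report that $N$ is not a product.

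\medskip
\textbf{Step 2: Lowering the genus.} Now write the components of $\mathcal B$ as $F_j\times[0,1]$. Apply the orbit-counting algorithm \cite{AHT} to the cells of the horizontal boundary of $\mathcal B$. This sorts the boundary curves of the vertical annuli into those on $F_j\times\{0\}$ and those on $F_j\times\{1\}$. Together with the orientation of $Z$, that determines the attaching maps up to isotopy.

Form $N'$ using the same attaching data, but with each $F_j$ of genus greater than two replaced by a surface $F_j'$ of genus two with the same boundary. We can triangulate $N'$ in polynomial time. The components of $\partial N'$ correspond to those of $\partial N$.

Suppose that some $F_j$ has positive genus, and that $F_j\times\{0\}$ and $F_j\times\{1\}$ lie in the same component $R$ of $\partial N$. This can be read off from $N'$. Choose curves $a,b\subset F_j$ that cross once. Then $a\times\{0\}$ and $a\times\{1\}$ are homologous in $N$. They are not homologous in $R$, as only the first meets $b\times\{0\}$. In this case we again report that $N$ is not a product. Otherwise, we output $N'$.

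\medskip
\textbf{Step 3: Comparing $N$ and $N'$.} In each $F_j$ that was replaced, choose a subsurface $G_j$ with one boundary curve that carries all but one of its handles. Choose $G_j'\subset F_j'$ in the same way. Removing the $G_j\times[0,1]$ from $N$, or the $G_j'\times[0,1]$ from $N'$, gives the same manifold $N_0$. The annuli $\partial G_j\times[0,1]$ join the two boundary components. Their boundary curves are essential in both $\partial N$ and $\partial N'$, having positive genus on each side.

These annuli are incompressible in $N$. So $N_0$ is irreducible, and the two components of $N_0\cap\partial N$ are $\pi_1$-injective in it. Hence $N'$ is irreducible, and normal forms in amalgamated products show that its boundary is $\pi_1$-injective. Thus $N'$ is an incompressible cobordism.

If either $N$ or $N'$ is a product, the annuli can be made vertical in it \cite[Lemma 3.4]{Wa}. Then $N_0$ is a product with these annuli as its vertical boundary. Attaching products along them shows that the other manifold is a product too.
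\end{proof}

\section{A 3-manifold built from a network}

We use a sutured Heegaard diagram whose generators are the routes. That the torsion of such a diagram is a sum over its generators is familiar from \cite{FJR}. Step 5 is a matrix version of Brown's criterion for one-relator groups \cite{Br}.

\begin{proof}[Proof of Theorem \ref{realise}]
Delete all vertices and edges that lie on no route.

\medskip
\textbf{Step 1: A Heegaard diagram.} Define a bipartite graph $\Gamma$ with signed and weighted edges. It has a vertex $\alpha_v$ for each vertex $v$ of the network other than the sink, and a vertex $\beta_v$ for each $v$ other than the source. An edge $e\colon u\to v$ of the network gives a positive edge from $\alpha_u$ to $\beta_v$, of weight $w(e)$. Each internal vertex $v$ gives a negative edge from $\alpha_v$ to $\beta_v$, of weight zero.

As the network is acyclic, perfect matchings of $\Gamma$ correspond to routes, and this preserves weight. All matchings have the same sign in the determinant of the signed matrix of $\Gamma$. To see this, let $\mathcal A$ be the adjacency matrix of the network, with an indeterminate for each edge. Since $\det(1-\mathcal A)=1$, the cofactor formula shows that our determinant is, up to sign, the (source, sink) entry of $(1-\mathcal A)^{-1}=\sum_i\mathcal A^i$.

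Take an annulus for each vertex of $\Gamma$, with oriented core $\alpha_v$ or $\beta_v$. Plumb these once for each edge, with the given sign, to get an oriented surface $\Sigma_0$. Attach a connected planar surface along all of $\partial\Sigma_0$, leaving three further boundary curves $\ell_0,\ell_1,\ell_2$. Call the result $\Sigma$. Form $N$ from $\Sigma\times[0,1]$ by attaching 2-handles along the $\alpha_v\times\{0\}$ and the $\beta_v\times\{1\}$. Its boundary consists of $\partial\Sigma\times[0,1]$ and two connected surfaces $R=R_-$ and $R_+$.

The intersection matrix of the $\alpha$ and $\beta$ curves has determinant plus or minus the number of routes. So $H_*(N,R_\pm;\Q)=0$. Let $W$ be the double of $N$ along $R_+$. Its two ends are copies of $R$. Each rational class on $R$ extends uniquely over $W$. The extension is pulled back by the folding map $W\to N$, so it agrees on the two ends.

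The union of $\Sigma_0\times[0,1]$ and the 2-handles deformation retracts to a copy of $\Gamma$. By Mayer--Vietoris, $H_1(\Sigma_0)\oplus\langle\ell_1,\ell_2\rangle$ is a direct summand of $H_1(\Sigma;\Z)$. Hence we can compute classes $\psi_1,\psi_2\in H^1(N;\Z)$ such that $(\psi_1,\psi_2)$ restricts to the class of the weights on $\Gamma$, and takes the values $(1,0)$ on $\ell_1$ and $(0,1)$ on $\ell_2$.

\medskip
\textbf{Step 2: A gluing map.} Choose standard pairs of curves $a_j,b_j$ on the handles of $R$, of polynomial length. With $\ell_1$ and $\ell_2$, they form a basis for $H_1(R;\Z)$. We construct a homeomorphism $h$ of $R$ with
\[ h_*(c)=c-\psi_1(c)\ell_1-\psi_2(c)\ell_2\qquad\text{for } c\in\{a_j,b_j\}. \]
The coefficients may be exponentially large, so some care is needed.

Write $\Pi_i(\gamma)$ for the map $c\mapsto c+(c\cdot\gamma)\ell_i$ on $H_1(R)$. It is additive in $\gamma$. The required $h_*$ is a product of maps $\Pi_i(n\gamma)$, where $\gamma\in\{a_j,b_j\}$ and the integers $n$ have polynomially many digits. The map $\Pi_i(\gamma)$ is induced by opposite Dehn twists about $\gamma$ and about a curve that cobounds a pair of pants with $\gamma$ and $\ell_i$.

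Let $\theta$ be the product of opposite twists about $a_j$ and $b_j$. It acts on $\langle a_j,b_j\rangle$ by a matrix $\Theta$ of trace $3$, and conjugation by $\theta^r$ turns $\Pi_i(\gamma)$ into $\Pi_i(\Theta^r\gamma)$. Now $\Theta^r+\Theta^{-r}$ is multiplication by $\operatorname{tr}\Theta^r$. The traces $3,7,18,\dots$ grow exponentially, with successive ratios less than three. So the greedy algorithm writes $n$ as a signed sum of $O(\log|n|)$ of these traces and ones. Thus $\Pi_i(n\gamma)$ is induced by $O(1+\log^2|n|)$ twists. (This is the usual distortion of $\Z^2$ in $\Z^2\rtimes_\Theta\Z$.)

Let $f_0$ be the product of one twist about each $a_j$ and each $b_j$. Put $f=hf_0h^{-1}$, and let $Y$ be obtained by gluing the ends of $W$ using $f$. As $f$ is a product of polynomially many twists about curves of polynomial length, $Y$ can be triangulated in polynomial time. Its boundary tori are $T_i=\ell_i\times S^1$. Put $\mu_i=\{\mathrm{point}\}\times S^1$, oriented coherently.

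\medskip
\textbf{Step 3: The cohomology of $Y$.} A class on $R$ is fixed by $f_0$ exactly when it vanishes on all the $a_j$ and $b_j$. So the classes fixed by $f$ are those that vanish on all the $h(a_j)$ and $h(b_j)$. These are the restrictions of the classes $\psi_y=y_1\psi_1+y_2\psi_2$. By Mayer--Vietoris, a rational class $\phi$ on $Y$ is freely determined by $\phi(\mu_0)$ and its restriction $\psi_y$ to $W$.

Let $\zeta$ be an arc in $R$ from $\ell_0$ to $\ell_i$. Then $\mu_i-\mu_0$ is homologous to the sum of two cycles. One is formed from the copies of $\zeta$ at the two ends of $W$ and two vertical arcs, and it is killed by folding. The other is $\pm(f(\zeta)-\zeta)$, a combination of the twisting curves $h(a_j)$ and $h(b_j)$. The class $\phi$ vanishes on both, which proves (1).

\medskip
\textbf{Step 4: The Fox matrix.} Fix a rational $y\ne0$, and let $\phi=(1,\epsilon y)$ for a small rational $\epsilon>0$. The manifold $W$ is built from $R\times I$ by attaching 1-handles with belt circles the $\alpha$ curves, and 2-handles along the $\beta$ curves. These are followed by 1-handles and 2-handles for the mirror copies of the $\beta$ and $\alpha$ curves respectively. So $\pi_1Y$ has a presentation
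\[ \langle\, g_i,\ s_j,\ \tau\mid r_i=1,\ s_j=\tau u_j\tau^{-1}\rangle. \]
Here the $s_j$ freely generate $\pi_1R$, the $g_i$ and $r_i$ come from the 1-handles and 2-handles, and the $r_i$ and $u_j$ are words in the $g_i$ and $s_j$. We orient the $\mu_i$ so that $\tau=\mu_0$. Then $\phi(\tau)=1$, and $\phi$ is $O(\epsilon)$ on the other generators.

Since $\tau-1$ is invertible, the first homology of $Y$ over $\Lambda_\phi$ or $\bar\Lambda_\phi$ is the cokernel of the Fox matrix with the $\tau$ column removed. This is a square matrix
\[ \begin{pmatrix}A&B\\-\tau U'&1-\tau U\end{pmatrix}, \]
where $A,B,U,U'$ have entries from $\Z[\pi_1W]$ and $A=(\partial r_i/\partial g_j)$. For small $\epsilon$, the block $1-\tau U$ is invertible. The cokernel is therefore that of
\[ A'=A+B(1-\tau U)^{-1}\tau U'. \]
Every term of $A'-A$ has $\phi$-value at least $1/2$, and every term of $A$ has value $O(\epsilon)$.

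The matrix $A$ is block triangular, with one diagonal block for $N$ and one for its mirror image. Each diagonal block has one term for each edge of $\Gamma$, with the sign of that edge, up to changing the signs of rows and columns. The group element in this term is a loop that crosses the edge from the 2-handle to the 1-handle, joined to the basepoint by paths depending only on the row and the column. The direction of crossing is opposite in the two blocks.

A \emph{transversal} of a matrix is a choice of terms, one in each row and each column. Its \emph{value} is the sum of their $\phi$-values. By Step 1, the transversals of $A$ correspond to ordered pairs $(\gamma,\gamma')$ of routes. They all have the same sign in the determinant, and their values are
\[ \text{constant}+\epsilon\,y\cdot\big(w(\gamma)-w(\gamma')\big). \]
For small $\epsilon$, every other transversal of $A'$ has larger value than all of these. So the number of transversals of $A'$ of least value is the number of lightest routes times the number of heaviest routes.

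\medskip
\textbf{Step 5: Fibredness for small $\epsilon$.} Over $\bar\Lambda_\phi$, this number is, up to sign, the lowest coefficient of $\det A'$. If $y$ is not simple, then $\det A'$ is not a unit, and $\phi$ is not fibred by (F2).

Suppose that $y$ is simple. Let $\Delta$ be the monomial matrix formed by the transversal of least value, and write $A'=(1-\Omega)\Delta$. Give each entry of $\Omega$ the least value of its terms. A cycle of distinct indices in $\Omega$ describes how to change $\Delta$ into another transversal, and so has positive total value. A long walk consists of many such cycles and a path of bounded length. Hence the values of the entries of $\Omega^r$ tend to infinity with $r$. So $\sum_r\Omega^r$ converges over $\Lambda_\phi$, the matrix $A'$ is invertible, and $\phi$ is fibred by (F1).

\medskip
\textbf{Step 6: An explicit neighbourhood.} The three coordinate classes on $Y$ are integral, and linear algebra gives cocycles for them with polynomially many digits. By \eqref{normbound}, we can compute a bound $m\geq 1$ for their norms, also with polynomially many digits. Put $\delta=1/4m$ and suppose that $0<\|y\|_\infty<\delta$.

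Let $a\in\Z^3$ with $\|a\|_\infty\le2m$, and let $0<\epsilon\le1$. The sign of $a\cdot(1,\epsilon y)$ is the sign of the first entry of $a$ if that entry is non-zero, and is otherwise the sign of $a\cdot(0,y)$. So $(1,y)$ is $m$-equivalent to $(1,\epsilon y)$. Theorem \ref{walls} and Step 5 now give (2).
\end{proof}

\section{Networks with many lightest routes}\label{sec:paths}

\begin{proof}[Proof of Theorem \ref{paths}]
Put $s=2^m$ and $B=s2^m$. A \emph{digit} is an element of $\{0,\dots,s-1\}$. For a word $d=d_1\cdots d_j$ of digits, define
\[ z(d)=\sum_i d_i(4s)^{-i},\qquad J(d)=\big[z(d),\ z(d)+\tfrac13(4s)^{-j}\big]. \]
Appending a digit to $d$ replaces $J(d)$ by a subinterval.

\medskip
\textbf{Step 1: A cost function.} For a sequence $r$ of digits and an integer $\sigma$, put $\sigma_i=\sigma+r_1+\dots+r_{i-1}$. A function of $(r;\sigma,\lambda)$ is \emph{local} if it has the form $\sum_ig_i(r_i,\sigma_i,\lambda)$, where each $g_i$ is a rational polynomial that is affine in $\lambda$.

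For $j=0,\dots,m$, we work with sequences of length $n_j=2^j-1$. We construct a local function $F_j$, a linear function $L_j(r)=\sum_ic_ir_i$ with $c_i\ge0$, and a sequence $r(d)$ for each word $d$ of length $j$, such that:
\begin{enumerate}
\item[(i)] $L_j(r(d))=z(d)$;
\item[(ii)] $F_j(r(d);\sigma,\lambda)$ does not depend on $\sigma$;
\item[(iii)] if $\lambda\in J(d)$, $0\le\sigma\le B-sn_j$ and $r\ne r(d)$, then $F_j(r;\sigma,\lambda)\ge F_j(r(d);\sigma,\lambda)+1$.
\end{enumerate}
For $j=0$, both functions are zero and the sequence is empty.

For the inductive step, put $h=(4s)^{-j-1}$. The function
\[ H(r;\sigma)=\sum_ic_ir_i\sigma_i=\sigma L_j(r)+H(r;0) \]
is local. Write a sequence of length $n_{j+1}$ as $(u,a,v)$, with $a$ the middle digit. Put $\sigma'=\sigma+|u|+a$, where $|u|$ is the sum of the digits of $u$. Define
\begin{align*}
F_{j+1}&=C\big(F_j(u;\sigma,\lambda)+F_j(v;\sigma',\lambda)\big)
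 +\frac3h\big(ha^2-2\lambda a+2H(v;\sigma')-2H(u;\sigma)\big),\\
L_{j+1}&=L_j(u)+ha,\qquad r(dd')=(r(d),d',r(d)),
\end{align*}
where $d'$ is a digit and $C=1+6(s^2+2s+4B)/h$. Then $F_{j+1}$ is local and (i) holds. Since $0\le L_j<1$, the second summand has modulus at most $(C-1)/2$ in the range relevant to (iii).

Let $\lambda\in J(dd')\subset J(d)$. By induction, the first summand takes the same value on all sequences with $u=v=r(d)$, whatever $a$ and $\sigma$ are. It is larger by at least $C$ on all other sequences. So we need only compare sequences with $u=v=r(d)$. For these,
\[ H(v;\sigma')-H(u;\sigma)=(|u|+a)z(d), \]
which gives (ii). Up to terms not involving $a$, the second summand is then
\[ 3h^{-2}\big(z(d)+ha-\lambda\big)^2. \]
This is at most $1/3$ when $a=d'$ and at least $4/3$ otherwise, which gives (iii). All coefficients have polynomially many digits in $m$.

\medskip
\textbf{Step 2: The basic network.} Take vertices $(i,\sigma)$ with $0\le i\le n_m$ and $0\le\sigma\le i(s-1)$, and with source $(0,0)$. For each digit $a$, join $(i-1,\sigma)$ to $(i,\sigma+a)$ by an edge whose weight is the term $g_i(a,\sigma,\lambda)$ of $F_m$. Join the last layer to a sink by edges of weight zero. Routes correspond to sequences $r$, and have weight $F_m(r;0,\lambda)$.

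Make a rational affine change of parameter so that all the intervals $J(d)$ lie in $I_0$, and clear denominators. The weights now have the form $(\lambda,1)\cdot w(e)$ with $w(e)\in\Z^2$. This gives a network $G$ of size $2^{O(m)}$. For each of the $2^{m^2}$ words $d$ of length $m$, the route $r(d)$ is the only lightest route for some rational $\lambda\in I_0$. To prove (1), add an edge from source to sink that is heavier than every other route for all $\lambda\in[0,1]$.

\medskip
\textbf{Step 3: Encoding a formula.} Take $m=\lceil\sqrt n\rceil$, and assume that there is at least one clause. The digits of a route in positions $1,2,4,\dots,2^{m-1}$ contain $m^2$ bits, and we read the first $n$ of these as a truth assignment. For the route $r(d)$, these digits are $d_1,\dots,d_m$. So every assignment comes from some $r(d)$.

For each clause, take two copies of every vertex of $G$, recording whether the bits read so far satisfy the clause, and lift the edges accordingly. Start at the unsatisfied copy of the source. Join the satisfied copy of the sink to a new sink by one edge, and join the unsatisfied copy to it by two edges, all of weight zero. A route of $G$ then has one lift if it satisfies the clause, and two lifts of equal weight if it does not.

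Connect these networks in series. The number of lightest routes in the result is the product of the numbers for the clauses. It equals one exactly when $G$ has a unique lightest route and that route satisfies every clause. This happens for some rational $\lambda\in I_0$ if the formula is satisfiable, and never if it is not. Adding a heavy edge as in Step 2 proves (2).
\end{proof}

\begin{remark}
The reduction in Theorem \ref{hard} is subexponential rather than polynomial. We do not know whether fibredness is \NP-hard for some fixed value of $b_1$, or whether the number of faces in Theorem \ref{faces} can be exponential in $t$.
\end{remark}

\end{document}
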